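\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{rmk}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\p}{\partial}
\newcommand{\cO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cR}{\mathcal R}
\newcommand{\cG}{\mathcal G}
\newcommand{\cE}{\mathcal E}
\newcommand{\su}{\mathsf u}
\newcommand{\nn}[1]{|\!|\!|#1|\!|\!|}

\title[Shock development without symmetry]{Shock development for elastic waves and hyperbolic systems without symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We continue smooth elastic waves past the formation of a shock, with no assumption of symmetry or analyticity. The result holds for symmetrizable systems of conservation laws in any dimension $d\geq2$ whose speeds have constant multiplicity near the direction of propagation. If a smooth solution forms a nondegenerate cusp in the fastest family, and the slowness surface of that family is curved, then it extends to a weak solution with a Lax shock. All Rankine--Hugoniot conditions are satisfied. The proof combines an energy estimate for the adjoint problem, uniform as the shock strength tends to zero, with a Newton iteration that resolves the weak singularities of the slower families one scale at a time.
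\end{abstract}

\tableofcontents

\section{Introduction}
This article studies elastic waves after their first singularity. The displacement $U$ of a homogeneous isotropic hyperelastic body in $\mathbb R^d$ solves a system with several wave speeds,
\begin{equation}\label{elastic}
\p_t^2U-c_2^2\Delta U-(c_1^2-c_2^2)\nabla(\nabla\cdot U)=\nabla\cdot N(\nabla U),\qquad c_1>c_2>0,
\end{equation}
where $N$ vanishes to second order and is derived from a stored energy.

John \cite{John} proved that small radial solutions of \eqref{elastic} can become singular. An, Chen and Yin \cite{ACY3,ACY2} used shock formation in plane waves to obtain ill-posedness in $H^3(\mathbb R^3)$ and $H^{11/4}(\mathbb R^2)$. These works stop when the fastest characteristics first meet. At that time $\nabla U$ is still continuous. The \emph{shock development problem} asks whether the solution goes on, with a front across which $\nabla U$ jumps. We show that \textit{every nondegenerate singularity of a smooth pressure wave develops into a shock front, without any symmetry}. This holds near the natural state in 2D, and also in 3D wherever the two shear speeds differ.

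In one space dimension, shocks were constructed from the first singularity by Lebaud \cite{Leb} and Chen--Dong \cite{CD} for the $p$-system, and by Ding--Yin \cite{DY} and Yin--W.~Zhu \cite{YW} for $n\times n$ systems. For the Euler equations under symmetry we refer to Yin \cite{Yin}, Christodoulou--Lisibach \cite{CL} and Buckmaster--Drivas--Shkoller--Vicol \cite{BDSV}. Without symmetry, Yin--L.~Zhu \cite{YZ} treated scalar laws. Christodoulou \cite{Ch19} solved the restricted problem for fluids, in which the jumps of entropy and vorticity are neglected. The theory of Majda \cite{Ma}, and its extension to weak shocks by M\'etivier \cite{Me} and Francheteau--M\'etivier \cite{FM}, starts from a front that is already present, with piecewise smooth data. In the development problem the front starts with zero strength and the gradient is unbounded. Moreover, the slower families carry singularities of their own, along surfaces that are not known in advance.

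\subsection{Background and main results}
We consider a system with smooth fluxes,
\begin{equation}\label{sys}
\p_tu+\p_xf^1(u)+\p_y\cdot f^y(u)=0,\qquad u\in\mathbb R^n,\quad (x,y)\in\mathbb R\times\mathbb R^{d-1}.
\end{equation}
We assume the following for $u$ near a state $u_*$ and $\eta\in\mathbb R^{d-1}$ near $0$.
\begin{itemize}
\item[(H1)] There is a smooth $S(u)>0$ such that $S\,Df^1$ and $S\,Df^y$ are symmetric.
\item[(H2)] The eigenvalues $\lambda_0<\lambda_1<\dots<\lambda_m$ of $Df^1(u)-\eta\cdot Df^y(u)$ have constant multiplicities, and $\lambda_0$ is simple.
\item[(H3)] The Hessian $\p_\eta^2\lambda_0(u_*,0)$ is nondegenerate.
\end{itemize}
Thus $\lambda_0$ is the speed of the fastest wave moving to the left. Condition (H3) is the convexity hypothesis of \cite{Me}.

Let $\su(z,t,y)$ and $X(z,t,y)$ be $C^\infty$ near the origin. Suppose that at the origin
\begin{equation}\label{cusp}
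\begin{gathered}
\su=u_*,\quad \su_z\neq0,\quad X=0,\quad X_y=0,\quad X_t=\lambda_0(u_*,0),\\
X_z=X_{zz}=0,\quad X_{zy}=0,\quad X_{zzz}>0>X_{zt}.
\end{gathered}
\end{equation}
Then $\{X_z=X_{zz}=0\}$ is a graph $z=z_c(y)$, $t=t_c(y)$, with $\nabla t_c(0)=0$. Its image under $(z,t,y)\mapsto(t,X,y)$ is the \emph{crease}. For $t<t_c(y)$ we have $X_z>0$, so a function $u$ is defined there by
\[
u(t,X(z,t,y),y)=\su(z,t,y).
\]
If this $u$ solves \eqref{sys}, we say that it has a \textbf{\textit{pre-shock}} at the origin. The quantity $X_z$ plays the role of the inverse density of characteristics. Conditions \eqref{cusp} say that it has a first zero, nondegenerate in $z$ and $t$. This is the cusp of Alinhac \cite{Al95}.

\begin{thm}\label{main}
Assume {\rm(H1)--(H3)}, let $u$ have a pre-shock at the origin, and let $k\geq1$. Then $u$ extends to a bounded weak solution of \eqref{sys} in a full neighborhood of the origin. There are $C^k$ hypersurfaces $x=\sigma_j(t,y)$, $t>t_c(y)$, $0\leq j\leq m$, issuing from the crease, with the following properties.
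\begin{enumerate}
\item The solution is continuous off $\Sigma=\{x=\sigma_0\}$. For $t>t_c(y)$ it is $C^1$ up to $\Sigma$ on each side, and it is $C^k$ off the $m+1$ hypersurfaces.
\item $\Sigma$ is a Lax shock of the family $\lambda_0$. The jump of $u$ across $\Sigma$ is comparable to $(t-t_c(y))^{1/2}$.
\item For $j\geq1$ the hypersurface $x=\sigma_j$ is characteristic for $\lambda_j$.
\end{enumerate}
\end{thm}

\begin{cor}\label{cor}
Let $(\p_tU,\nabla U)$ have a pre-shock in the pressure family of \eqref{elastic}, at a point where $\nabla U$ is small. Suppose that $d=2$, or that $d=3$ and the two shear speeds in the direction of propagation differ at that point. Then $U$ extends past the crease as a Lipschitz weak solution with a pressure shock.
\end{cor}

\begin{proof}
Put $F=\nabla U$. Adding to the stored energy a multiple of the null Lagrangian $(\operatorname{tr}F)^2-\operatorname{tr}F^2$ does not change the weak form of \eqref{elastic}. We may therefore take its quadratic part to be $\frac12c_2^2|F|^2+\frac12(c_1^2-c_2^2)(\operatorname{tr}F)^2$. The total energy is then a strictly convex entropy for the first-order system for $(\p_tU,F)$, which gives (H1). The nonzero speeds are simple and $0$ has multiplicity $d^2-d$, which gives (H2). Since $\lambda_0$ is close to $-c_1(1+|\eta|^2)^{1/2}$, (H3) holds. Finally, every weak solution satisfies $\p_t\operatorname{curl}F=0$, so $F$ remains a gradient.
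\end{proof}

\begin{rmk}
The hypotheses also hold for the acoustic waves of the full compressible Euler equations in any dimension. Whenever \eqref{sys} has a strictly convex entropy, the small Lax shock $\Sigma$ satisfies the entropy inequality \cite{Lax}.
\end{rmk}

\begin{rmk}
As usual in the development problem, the pre-shock is the datum. For its formation from open sets of initial data we refer to \cite{Ch07,LS,AS,SV} for fluids and to \cite{ACG} for one-dimensional systems. In Section \ref{examples} we construct smooth pre-shocks with arbitrary dependence on $y$, for general systems and for 2D elastic waves. We do not prove uniqueness of the continuation.
\end{rmk}

\subsection{Strategy of the proof}
Let $t$ measure the time from the crease. We first build an approximate solution with error $O(t^\infty)$. It is of class $C^{1,1/4}$ across $m$ characteristic surfaces. The idea of correcting a high-order approximation in spaces with weights $t^{-N}$ is taken from Alinhac \cite{Al89} and Christodoulou \cite{Ch19}. Two obstacles remain.

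The first is the linearized problem at a front of strength $\sqrt t$. The energy flux contains the tangential derivatives of the front with the wrong sign. We observe that the \emph{gradient} of a solution of the \emph{adjoint} problem has a flux of the right sign, by (H3). Duality then bounds the derivatives of the front, with no pseudodifferential symmetrizer. Estimating the gradient of an adjoint solution is an idea from the uniqueness proof of Oleinik \cite{Ol}.

The second is that the solution has too little regularity for the Sobolev theory, and its singular surfaces move when it is corrected. We use a Newton scheme with smoothing, as in Moser \cite{Mo}, in which every iterate is smooth on each side of the shock. At step $n$ the weak singularities are resolved down to a width $\delta_n$, while tangential frequencies stay below $\delta_n^{-\epsilon}$ with $\epsilon$ very small. The surfaces enter only through the norms, which are conormal norms of the kind used by Gu\`es \cite{Gu}. The correction starts at a time $t_n$ that is a still smaller power of $\delta_n$. All polynomial losses in $t$ are then harmless.

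\subsection{Organization of the paper}
Section \ref{geom} introduces the coordinates and function classes. Section \ref{approx} constructs the approximate solution. Section \ref{linear} contains the linear estimates, and Section \ref{newton} proves Theorem \ref{main}. Section \ref{examples} constructs pre-shocks.

\section{Geometry of the pre-shock}\label{geom}
{\it Normalization.} We replace $t$ by $t-t_c(y)$. The system becomes
\begin{equation}\label{sys2}
\cR(u):=\p_tf^0(u,y)+\p_xf^1(u)+\p_y\cdot f^y(u)=0,\qquad f^0=u-\nabla t_c\cdot f^y.
\end{equation}
Put $B=(Df^0)^{-1}Df^y$ and $A(u,\eta)=(Df^0)^{-1}Df^1-\eta\cdot B$. The dependence on $y$ is suppressed. A number $\lambda$ is an eigenvalue of $A(u,\eta)$ exactly when $\lambda=\lambda_j(u,\eta-\lambda\nabla t_c)$ for some $j$, and the eigenspaces agree. So (H1)--(H3) persist for small $y$. From now on $\lambda_j(u,\eta)$ denotes the eigenvalues of $A$. We write $\Pi_j$ for the eigenprojections and $L_j$ for smooth frames of left eigenvectors.

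After a smooth change of $z$ we have $X(z,0,y)=x_c(y)+z^3$. Hence
\begin{equation}\label{X}
X=s_0(t,y)+z^3-\beta(y)tz+O(|t|z^2+t^2|z|),\qquad s_0=X(0,t,y),\quad\beta>0.
\end{equation}
Let $\mu=X_z$. By the chain rule, the smooth function
\begin{equation}\label{blow}
\mu(\su_t+B\cdot\su_y)+(A(\su,X_y)-X_t)\su_z
\end{equation}
vanishes for $t\leq0$, so it is $O(t^\infty)$. Since $\lambda_0$ is simple and $\su_z\neq0$, we obtain
\begin{equation}\label{simple}
X_t=\lambda_0(\su,X_y)+O(z^2+|t|),\qquad (I-\Pi_0(\su,X_y))\su_z=O(z^2+|t|).
\end{equation}
In particular $\nabla_u\lambda_0\cdot\su_z=-\beta$ on the crease.

{\it Coordinates.} Let $u_c(y)=\su(0,0,y)$, $\gamma_j(y)=(\lambda_j-\lambda_0)(u_c,\nabla x_c)$ and $\xi_j=\gamma_j(0)$. Thus $0=\xi_0<\xi_1<\dots<\xi_m$. Choose cutoffs $\chi_j(\xi)$ with disjoint supports, equal to $1$ near $\xi_j$. Given functions $h=(h_0,\dots,h_m)$ of $(t,y)$, we define coordinates $(t,\xi,y)$ for $t>0$ by
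\begin{equation}\label{Xi}
x=\Xi:=s_0+t\vartheta+\sum_j\chi_jh_j,\qquad\vartheta=\xi+\sum_j\chi_j(\gamma_j(y)-\xi_j).
\end{equation}
The surface $\xi=\xi_j$ is $x=\sigma_j:=s_0+t\gamma_j+h_j$, and near it $\Xi=\sigma_j+t(\xi-\xi_j)$. The shock will be $\xi=0$, with $\xi>0$ behind it. We write $[\,\cdot\,]$ for the jump across $\xi=0$, right minus left. The surfaces $\xi=\xi_j$ with $j\geq1$ are called the \emph{lines}.

The unknowns are $u(t,\xi,y)$ and $h$. We must solve $\cR=0$ for $\xi\neq0$, together with
\begin{align*}
\cG&:=[f^1]-\p_y\sigma_0\cdot[f^y]-\p_t\sigma_0[f^0]=0,\\
\cE_j&:=\p_t\sigma_j-\lambda_j(u|_{\xi=\xi_j},\p_y\sigma_j)=0,\qquad 1\leq j\leq m.
\end{align*}
With $D=t\p_t$, taken at fixed $\xi$, we have
\begin{equation}\label{straight}
t(Df^0)^{-1}\cR(u)=Du+\frac{t}{\Xi_\xi}\big(A(u,\Xi_y)-\Xi_t\big)\p_\xi u+tB\cdot\p_yu.
\end{equation}
The eigenvalues of the coefficient of $\p_\xi u$ are
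\[
a_j=t\big(\lambda_j(u,\Xi_y)-\Xi_t\big)/\Xi_\xi .
\]
For $j\geq1$ we have $a_j=-\cE_j$ on the $j$th line.

{\it Function classes.} Let $\omega=\sqrt t+|\xi|$. We write $f\in\cO(W)$ if all derivatives $D^i\p_y^\nu(\omega\p_\xi)^lf$ are bounded by multiples of the weight $W$, on each side of $\xi=0$ and for small $t$. For $\kappa\in\{\frac14,\frac54\}$ the class $\cO^\kappa(W)$ is defined in the same way away from the lines. Near the $j$th line we require instead that $D^i\p_y^\nu\p_\xi^lf$ be
\[
\text{continuous and }O(W)\ \text{ if }l<\kappa,\qquad O(W|\xi-\xi_j|^{\kappa-l})\ \text{ if }l>\kappa.
\]
By the Leibniz rule, these classes are stable under products, with the weights multiplied. The classes with $W=1$ are stable under composition with smooth functions. Also, if $f\in\cO^{5/4}(W)$ vanishes on a line and $g\in\cO^{1/4}(W')$, then $fg\in\cO^{5/4}(WW')$ near that line.

{\it The background.} Let $\zeta$ be the root of $\zeta^3-\beta t\zeta=t\vartheta$ that has the sign of $\xi$ and satisfies $\zeta^2\geq\beta t$. Put $\mu_0=3\zeta^2-\beta t$. Then
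\[
|\zeta|\approx\sqrt t+|t\xi|^{1/3},\qquad\mu_0\approx\zeta^2,\qquad\omega\approx|\zeta|^3/t\gtrsim|\zeta|.
\]
Suppose that $h_0\in\cO(t^{7/4})$ and $h_j\in\cO(t^{5/4})$. By \eqref{X} and the implicit function theorem, $X(z,t,y)=\Xi$ has a root $z$ with
\begin{equation}\label{root}
z=\zeta(1+\cO(t^{1/4})),\qquad\mu=\mu_0(1+\cO(t^{1/4})).
\end{equation}
We set $\bar u=\su(z,t,y)$. Then $\bar u-u_c\in\cO(|\zeta|)$, and $\cR(\bar u)=O(t^\infty)$ by \eqref{blow}. As a function of $(t,x,y)$, each of the two branches of $\bar u$ is independent of $h$.

\section{Construction of an approximate solution}\label{approx}
\begin{prop}\label{app}
There are $h^a$, with $h^a_0\in\cO(t^{7/4})$ and $h^a_j\in\cO(t^{5/4})$, and $u^a=\bar u+v$, with $v\in\cO^{5/4}(t^{7/5})$ vanishing for $\xi<0$ and for $\xi\geq\xi_m$, such that $\cR$, $\cG$ and all $\cE_j$ are $O(t^\infty)$.
\end{prop}

We first solve the model equations in $\xi\geq0$. The model speeds are
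\[
a_j^0=(\gamma_j-\vartheta)/\vartheta_\xi\quad(j\geq1),\qquad a_0^0=-(\beta\zeta+\vartheta)/\vartheta_\xi .
\]

\begin{lem}\label{model}
Let $p'>p>\frac54$, and let $F$ vanish for $\xi\geq\xi_m$. Each of the following problems has a solution $w\in\cO^{5/4}(t^p)$ that vanishes for $\xi\geq\xi_m$ and depends linearly on the data.
\begin{itemize}
\item[(a)] $(D+a_j^0\p_\xi)w=F$ and $w|_{\xi=0}=g$. Here $j\geq1$, $g\in\cO(t^p)$, $F\in\cO^{1/4}(t^{p'}/\omega)$, and $F\in\cO^{5/4}(t^{p'})$ near the $j$th line.
\item[(b)] $(D+a_0^0\p_\xi-\beta t/\mu_0)w=F$, where $F\in\cO^{1/4}(t^p)$.
\end{itemize}
\end{lem}

\begin{proof}
(a) The quotient $a_j^0/(\xi_j-\xi)$ is smooth and positive, and it equals $1$ near $\xi_j$. So backward characteristics move away from $\xi_j$ and end on $\xi=0$ or $\xi=\xi_m$. Integration along them gives $|w|\leq Ct^p$. The factor $1/\omega$ costs only a logarithm.

The field $D$ commutes with the equation. The commutator with $\p_y$ is $(\p_ya_j^0/a_j^0)(F-Dw)$, and this quotient is smooth. By induction on $|\nu|$, all $D^i\p_y^\nu w$ are $O(t^p)$. Away from the $j$th line, the bounds on $\xi$-derivatives follow inductively from $\p_\xi w=(F-Dw)/a_j^0$.

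Near that line put $\varrho=\xi-\xi_j$ and $|\varrho|e^{s_1}=c$, with $c$ small and fixed. Then
\[
\p_\xi^lw(t,\xi)=\int_0^{s_1}e^{ls}(\p_\xi^lF)(te^{-s},\xi_j+\varrho e^s)\,ds+e^{ls_1}(\p_\xi^lw)(te^{-s_1},\xi_j\pm c).
\]
Since $p>\frac54$, this is $O(t^p)$ and continuous across $\varrho=0$ for $l\leq1$. It is $O(t^p|\varrho|^{5/4-l})$ for $l\geq2$. The same formula applies to $D^i\p_y^\nu w$.

(b) In the variables $(\zeta,t,y)$ the equation reads $t\p_t(\mu_0w)=\mu_0F$, and we integrate from $\xi=\xi_m$. For $\xi\geq\xi_1/2$ we use the coordinates $(\zeta,\xi,y)$, in which $t=\zeta^3/(\vartheta+\beta\zeta)$. The classes are unchanged if $D$ is replaced by $\zeta\p_\zeta$ in these coordinates. The integration is in $\xi$, so it takes $\cO^{1/4}$ to $\cO^{5/4}$. For $\xi\leq\xi_1/2$, the fields $t\p_t,\zeta\p_\zeta,\p_y$ of the coordinates $(\zeta,t,y)$ and the fields $D,\omega\p_\xi,\p_y$ are combinations of each other with coefficients in $\cO(1)$. So we may differentiate under the integral in $t$.
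\end{proof}

\begin{proof}[Proof of Proposition \ref{app}]
Let $u=\bar u+v$ and $v_j=L_j(u_c,\nabla x_c)v$, and put $v'=(v_1,\dots,v_m)$. For $p\geq\frac32$, let $\mathcal X_p$ consist of the pairs $(v,h)$ with $v$ supported in $0\leq\xi\leq\xi_m$ and
\[
v'\in\cO^{5/4}(t^p),\quad v_0\in\cO^{5/4}(t^{p-1/10}),\quad h_0\in\cO(t^{p+1/4}),\quad h_j\in\cO(t^{p-1/4}).
\]
We compute the equations for $(v,h)\in\mathcal X_{3/2}$. On the support of $v$ we have $\zeta\leq Ct^{1/3}$.

{\it Interior equations.} Subtract \eqref{straight} for $\bar u$ from \eqref{straight} for $u$, and apply $L_j=L_j(u,\Xi_y)$. This gives
\begin{align*}
e_j:={}&L_jDv+a_jL_j\p_\xi v+tL_jB\cdot\p_yv\\
&+\frac t\mu L_j\big(A(u,X_y)-A(\bar u,X_y)\big)\su_z+tL_j\big(B(u)-B(\bar u)\big)\cdot\su_y .
\end{align*}
For $j\geq1$ we modify $e_j$ by replacing $a_j$ with $a_j+\chi_j\cE_j$, which vanishes on the $j$th line. By \eqref{simple} and \eqref{root},
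\begin{equation}\label{speeds}
a_j-a_j^0\in\cO^{5/4}(t^{1/4}),\qquad a_0-a_0^0\in\cO^{5/4}(t^{1/4}\omega).
\end{equation}
Write $\mathbf v=(v,Dv,\omega\p_\xi v,\p_yv)$. Since $t/\mu_0\approx\zeta/\omega$ and $\nabla_u\lambda_0\cdot\su_z=-\beta$ on the crease, we find
\begin{align}
e_j&=(D+a_j^0\p_\xi)v_j+\cO^{5/4}(t^{1/4}/\omega)\,\mathbf v,\qquad j\geq1,\label{e1}\\
e_0&=(D+a_0^0\p_\xi-\beta t/\mu_0)v_0+\cO(1)\,v'+\cO^{5/4}(t^{1/4})\,\mathbf v.\label{e2}
\end{align}
In the remainder of \eqref{e1}, the coefficient of $\p_\xi v$ vanishes on the $j$th line. The coefficient $\cO(1)$ in \eqref{e2} is independent of $(v,h)$.

{\it Jump conditions.} Averaging the Jacobians between the two states $u^\pm$, we write $\cG=\overline{Df^0}\,(\bar A-\p_t\sigma_0)[u]$. The matrix $\bar A$ is unchanged when $u^+$ and $u^-$ are exchanged. Therefore
\[
\bar A=A\big(\tfrac12(u^++u^-),\p_y\sigma_0\big)+O(|[u]|^2).
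\]
Let $\bar\lambda$ be its smallest eigenvalue and $\bar\Pi$ the corresponding projection. It suffices to make $\p_t\sigma_0-\bar\lambda$ and $g_j:=L_j(u_c,\nabla x_c)(I-\bar\Pi)[u]$, $j\geq1$, vanish to infinite order.

The roots $z^\pm$ on the two sides are $\sqrt t$ times smooth functions of $\sqrt t$, $h_0/t^{3/2}$ and $y$. They satisfy
\[
z^\pm=\pm\sqrt{\beta t}+\frac{h_0}{2\beta t}+O\big(t+h_0^2t^{-5/2}\big).
\]
By the midpoint rule, $[\bar u]=(z^+-z^-)\su_z(\frac{z^++z^-}2,t,y)+O(t^{3/2})$. Together with \eqref{simple}, this yields
\begin{align}
\p_t\sigma_0-\bar\lambda&=\p_th_0+\sqrt t\,F_0\big(\sqrt t,h_0/t^{3/2},y\big)+\cO(1)(v,\p_yh_0),\label{e3}\\
g_j&=v_j+\cO(\sqrt t)\,v+t^{3/2}F_j\big(\sqrt t,h_0/t^{3/2},\p_yh_0/t,y\big).\label{e4}
\end{align}
The functions $F_j$ are smooth, and $F_0(0,\tau,y)=\tau/2+O(\tau^2)$. On the $j$th line we have in the same way, with $\tilde F_j$ smooth,
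\begin{equation}\label{e5}
\cE_j=\p_th_j+t^{1/3}\tilde F_j\big(t^{1/3},h_j/t,y\big)+\cO(1)(v,\p_yh_j).
\end{equation}

{\it Iteration.} We call \emph{principal} the first terms of \eqref{e1}, \eqref{e2}, \eqref{e4} and \eqref{e5}, and the expression $\p_th_0+h_0/(2t)$ in \eqref{e3}. Given $V=(v,h)$, define $\Gamma(V)$ by equating the principal terms to minus the remainders evaluated at $V$. We solve by Lemma \ref{model} and by integration from $t=0$. Then $\Gamma(0)\in\mathcal X_{3/2}$.

Let $V,\tilde V\in\mathcal X_{3/2}$ with $V-\tilde V\in\mathcal X_p$. The coefficients above depend smoothly on $v/\zeta$, $h_0/t^{3/2}$, $h_j/t$ and the $D$- and $\p_y$-derivatives of the last two. These quantities have weight $t^{1/4}$, and their differences have weight $t^{p-5/4}$. So the differences of the five remainders have weights
\[
t^{p+3/20}/\omega,\qquad t^p,\qquad t^{p-1/2},\qquad t^{p+1/4},\qquad t^{p-11/12}.
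\]
The first difference is of class $\cO^{5/4}$ near the $j$th line, by the product rule of Section \ref{geom}. Hence $\Gamma(V)-\Gamma(\tilde V)\in\mathcal X_{p+1/10}$.

The iterates $V_i=\Gamma^i(0)$ thus satisfy $V_{i+1}-V_i\in\mathcal X_{3/2+i/10}$. By Borel summation, with cutoffs in $t$, there is $V$ such that $V-V_i\in\mathcal X_{3/2+i/10}$ for every $i$. For this $V$, all of \eqref{e1}--\eqref{e5} are $O(t^\infty)$. So is the modification of $e_j$, which is a multiple of $\cE_j$.
\end{proof}

We record the behavior of $u^a$ near the shock. On both sides of $\xi=0$,
\begin{equation}\label{nearshock}
a_0=-\beta\zeta-\xi+\cO(t^{1/4}\omega),\qquad[u^a]=(z^+-z^-)\,\su_z(0,0,y)+O(t),
\end{equation}
and $z^+-z^-\approx\sqrt t$.

{\it Smoothing the weak singularities.} Let $\phi_\delta(\xi)$ be a compactly supported mollifier of width $\delta$ whose moments of orders $1$, $2$ and $3$ vanish. Define
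\[
u^\delta=u^a+\sum_{j\geq1}\chi_j(\phi_\delta*u^a-u^a),\qquad\rho_\delta=\min\Big(1,\ \delta+\min_{j\geq1}|\xi-\xi_j|\Big).
\]

\begin{lem}\label{moll}
Uniformly in $\delta$, the function $u^\delta$ obeys the bounds of $u^a$ with $|\xi-\xi_j|$ replaced by $\rho_\delta$. For $l=0,1$ we have $|D^i\p_y^\nu\p_\xi^l(u^\delta-u^a)|\leq C\delta^4\rho_\delta^{-11/4-l}$. Moreover,
\[
|\cR(u^\delta)|\leq Ct^{-1}\delta^4\rho_\delta^{-11/4}\,\mathbf 1_{0<\xi<2\xi_m}+O(t^\infty).
\]
\end{lem}

\begin{proof}
We may assume that the $\chi_j$ are supported in $\xi<2\xi_m$. Let $f\in\cO^{5/4}(1)$. Where $|\xi-\xi_j|\geq C\delta$, Taylor's formula gives $|\phi_\delta*f-f|\leq C\delta^4\rho_\delta^{-11/4}$. Closer to the line, the same bound follows after subtracting the affine Taylor polynomial of $f$ at $\xi_j$. Derivatives are treated in the same way. This proves the first two assertions, and the third away from the lines.

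Near the $j$th line write \eqref{straight} as $P(u)=A_j(t,y)\p_\xi u+\mathcal N(u)$. Here $A_j$ is the coefficient of $\p_\xi u$ for $u^a$, evaluated on the line. Then $\mathcal N(u^a)\in\cO^{5/4}(1)$, and
\[
P(u^\delta)=\phi_\delta*P(u^a)+\big(\mathcal N(u^a)-\phi_\delta*\mathcal N(u^a)\big)+\big(\mathcal N(u^\delta)-\mathcal N(u^a)\big).
\]
The first term is $O(t^\infty)$, and the second has just been estimated. In the third, $\p_\xi(u^\delta-u^a)$ carries a coefficient of size $O(\rho_\delta)$.
\end{proof}

Note that $\delta^4\rho_\delta^{-11/4}$ is $O(\delta^{5/4})$ in $L^\infty$ and $O(\delta^{7/4})$ in $L^2(0,2\xi_m)$.

\section{Linear estimates}\label{linear}
In this section $x$ stands for $t\xi$, the index $\alpha$ runs over $(t,x,y)$, and $y\in\mathbb T^{d-1}$. We consider, for $t_*<t<T$,
\begin{equation}\label{lin}
\p_\alpha(\cA^\alpha w)=F\quad(x\neq0),\qquad[\cA^xw]=\p_t(b^t\varphi)+\p_y\cdot(b^y\varphi)+G .
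\end{equation}
The unknowns are $w$ and the scalar $\varphi(t,y)$. All functions are smooth on each side of $x=0$. The unknowns and the data vanish near $t=t_*$ and for large $|x|$. We assume the following, with a constant $C_0$.
\begin{itemize}
\item[(L1)] The $\cA^\alpha$ are symmetric, $\cA^t\geq C_0^{-1}$, and $|\cA^\alpha|+t|\nabla\cA^\alpha|+|\p_y\cA^\alpha|\leq C_0$. There is a smooth $R$ with $R^T\cA^tR=I$ and $R^T\cA^xR$ diagonal.
\item[(L2)] At $x=0^-$ we have $\cA^x\geq\sqrt t/C_0$. At $x=0^+$ there is a vector $e$ with $|e|\approx1$ and $\cA^xe=-a\cA^te$, where $a\approx\sqrt t$. On $e^\perp:=\{q:q\cdot\cA^te=0\}$ we have $\cA^x\geq C_0^{-1}$. Furthermore,
\begin{gather*}
|b^t-\cA^te|+|b^y-\cA^ye|\leq C_0\sqrt t,\qquad t|\p_tb^t|+|\p_yb^t|+|\p_yb^y|\leq C_0,\\
\sup_{q\in e^\perp,\,|q|=1}|q\cdot(\eta\cdot\cA^y)e|\geq|\eta|/C_0\qquad\text{for all }\eta\in\mathbb R^{d-1}.
\end{gather*}
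\end{itemize}
Let $\nn\cdot$ be the space-time $L^2$ norm with weight $t^{-N}$ on $x>0$ and on the boundary, and with weight $t^{-N-1}$ on $x<0$.

\subsection{The $L^2$ estimate}
\begin{prop}\label{L2}
If $T$ is small and $N$ is large in terms of $C_0$, then \eqref{lin} has a smooth solution. Every smooth solution satisfies
\begin{equation}\label{base}
N\nn{t^{-1/2}w}^2+\nn{t^{1/2}w|_{x=0^\pm}}^2+\nn{\nabla\varphi}^2\leq C\big(N^{-1}\nn{t^{1/2}F}^2+\nn{t^{-1/4}G}^2\big),
\end{equation}
where $C$ depends only on $C_0$.
\end{prop}

\begin{proof}
Following Friedrichs, we first replace each $\p_{y_i}$ by a central difference quotient, for which we keep the same notation. It is bounded and skew-adjoint, and it commutes with derivatives. Its commutator with a function $f$ has norm at most $\sup|\nabla_yf|$ on $L^2$. The problem \eqref{lin} and the adjoint problem below are then bounded perturbations of one-dimensional problems with the correct number of boundary conditions. They have smooth solutions, by characteristics and iteration. The constants below do not depend on the mesh.

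On $x<0$ all modes leave the domain at $x=0$. The standard energy estimate bounds $w$ there, together with the flux $\cA^xw\cdot w\geq c|\cA^xw|^2$. Because of the extra power of $t$ in the weight, $\cA^xw|_{0^-}$ can be included in $G$. From now on $x>0$.

{\it Step 1. The adjoint problem.} Let $g$ be a test function, and solve backward in time
\begin{equation}\label{adj}
\cA^\alpha\p_\alpha V=0,\qquad b^t\cdot V_t+b^y\cdot V_y=g\ \text{ at }x=0,\qquad V=0\text{ near }t=T.
\end{equation}
At $x=0$ write $\p_\alpha V=p_\alpha e+q_\alpha$ with $q_\alpha\in e^\perp$, and let $|q|=\sum|q_\alpha|$. Pair the interior equation with vectors of $e^\perp$. The terms in $p_t$ and $p_x$ drop out, so the last condition in (L2) gives $|p_y|\leq C|q|$. The boundary condition then gives $|p_t|\leq C(|g|+|q|)$. Now pair the interior equation with $e$. By (L2) its tangential part equals $g+O(\sqrt t)(|V_t|+|V_y|)$. Therefore
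\[
\sqrt t\,|p_x|\leq C\big(|g|+\sqrt t\,|q|\big).
\]
For a constant $\kappa>0$, consider the flux
\[
\Phi=\sqrt t\,(\cA^xV_t\cdot V_t+\cA^xV_x\cdot V_x)+\kappa\,\cA^xV_y\cdot V_y .
\]
If $\sqrt T\leq\kappa$, the three bounds imply
\[
\Phi\geq c\sqrt t\,|q|^2-C(t+\kappa\sqrt t)|q|^2-C|g|^2.
\]
We fix $\kappa$ small and then $T$ small. This gives
\begin{equation}\label{flux}
\Phi\geq c\sqrt t\,(|V_t|^2+|V_y|^2)-C|g|^2 .
\end{equation}

Differentiate the interior equation in $t$, $x$ and $y$. Multiply the resulting equations by $t^{2N+1/2}V_t$, $t^{2N+1/2}V_x$ and $\kappa t^{2N}V_y$, respectively. By (L1), the commutators are bounded by $C/t$ times the energy density $t^{2N}\{\sqrt t(|V_t|^2+|V_x|^2)+\kappa|V_y|^2\}$. The derivative of the weight absorbs them. Let $\|\cdot\|_*$ be the $L^2$ norm with weight $t^N$. Using \eqref{flux}, we obtain
\begin{equation}\label{adjest}
N^{1/2}\|t^{-1/2}V_y\|_*+\|t^{-1/4}\nabla V\|_*+\|t^{1/4}(V_t,V_y)|_{x=0}\|_*\leq C\|g\|_* .
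\end{equation}

{\it Step 2. The tangential derivatives of the front.} Test \eqref{lin} against $\p_iV$, where $\p_i=\p_{y_i}$. By \eqref{adj},
\begin{align*}
\int_{x=0}\varphi\,\p_ig={}&\iint F\cdot\p_iV-\iint w\cdot[\p_i,\cA^\alpha]\p_\alpha V\\
&+\int_{x=0}\varphi\big([\p_i,b^t]\cdot V_t+[\p_i,b^y]\cdot V_y\big)+\int_{x=0}G\cdot\p_iV .
\end{align*}
The commutators are bounded. Since $g$ is arbitrary, \eqref{adjest} yields
\begin{equation}\label{phiy}
\nn{\varphi_y}\leq C\big(N^{-1/2}\nn{t^{1/2}F}+\nn{t^{1/4}w}+\nn{t^{-1/4}\varphi}+\nn{t^{-1/4}G}\big).
\end{equation}

{\it Step 3. The direct energy.} Let $\Theta=\cA^xw|_{x=0}$. By (L2),
\[
\Theta\cdot w\leq-c\,t^{-1/2}(e\cdot\Theta)^2+C|\Theta|^2,\qquad\sqrt t\,|w|\leq C|\Theta|\qquad\text{at }x=0.
\]
Hardy's inequality gives $\nn{\varphi/t}\leq N^{-1}\nn{\varphi_t}$. As $e\cdot b^t\approx1$, the boundary condition gives
\begin{equation}\label{phit}
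\nn{\varphi_t}+\nn\Theta\leq C\big(\nn{e\cdot\Theta}+\nn{\varphi_y}+\nn G\big).
\end{equation}
Multiply the interior equation by $t^{-2N}w$ and use these bounds. For small $T$ we get
\[
N\nn{t^{-1/2}w}^2+\nn{t^{-1/4}e\cdot\Theta}^2\leq C\big(N^{-1}\nn{t^{1/2}F}^2+\nn{\varphi_y}^2+\nn G^2\big).
\]
Insert \eqref{phiy}. The terms $\nn{t^{1/4}w}$ and $\nn{t^{-1/4}\varphi}$ are at most $T^{3/4}\nn{t^{-1/2}w}$ and $T^{3/4}\nn{\varphi_t}$, so they are absorbed. This proves \eqref{base} for the difference problem.

{\it Step 4. Removal of the mesh.} A smooth solution of \eqref{lin} solves the difference problem with errors that tend to zero. Hence it satisfies \eqref{base}.

For existence, differentiate the difference problem in $t$ and $y$, and also in $x$ away from the boundary. Near the boundary $\cA^x$ is invertible, so normal derivatives are given by the equation. The boundary commutators involve only lower derivatives of $w|_{x=0}$ and $\nabla\varphi$. The interior commutators are absorbed by taking $N$ large, now in terms of $t_*$ and the order. So all Sobolev norms are bounded uniformly in the mesh, and a subsequence converges to a smooth solution.
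\end{proof}

\subsection{Conormal estimates}
Put $w=Rw'$. In the coordinates $(t,\xi,y)$ the interior equation becomes
\begin{equation}\label{diag}
Dw'+\operatorname{diag}(a_j)\p_\xi w'+B'\cdot\p_yw'+C'w'=F':=tR^TF .
\end{equation}
Fix $\delta'>0$. Choose a smooth $\varpi(\xi)$ with $|\varpi|\approx\delta'+|\xi-\xi_j|$ near each line and $|\varpi|\approx|\xi|$ elsewhere, such that all $(\varpi\p_\xi)^i\varpi'$ are bounded uniformly in $\delta'$. Let $Z$ range over the commuting fields $D$, $\p_y$ and $\varpi\p_\xi$. For a number $0<\ell\leq t_*^2$ and an integer $k_1$, we assume:
\begin{itemize}
\item[(L3)] We have $|R|+|R^{-1}|+|B'|+|C'|\leq C_0$. For $1\leq|\nu|\leq k_1$,
\[
|Z^\nu a_j|\leq C_0\ell^{1-|\nu|}(|a_j|+|\varpi|),\qquad|Z^\nu B'|+\ell|Z^\nu C'|\leq C_0\ell^{1-|\nu|}.
\]
At $x=0^\pm$, the $Z^\nu$-derivatives of $\cA^xR$, $b^t$, $b^y$, $\p_tb^t$ and $\p_y\cdot b^y$ are bounded by $\ell^{1/2-|\nu|}$.
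\end{itemize}

\begin{prop}\label{high}
Assume {\rm(L1)--(L3)}, and let $T$ be small in terms of $C_0$ and $k_1$. With $C$ depending only on $C_0$ and $k_1$,
\[
\sum_{|\nu|\leq k_1}\ell^{|\nu|}\big(\|Z^\nu w'\|_{L^2}+\|Z^\nu\varphi\|_{L^2}\big)\leq Ct_*^{-C}\sum_{|\nu|\leq k_1}\ell^{|\nu|}\big(\|Z^\nu F'\|_{L^2}+\|Z^\nu G\|_{L^2}\big).
\]
\end{prop}

\begin{proof}
Let $w_j'$ be the component of $w'$ with speed $a_j$. Define, pointwise,
\begin{gather*}
m_i=\sum_{|\nu|\leq i}\ell^{|\nu|}|Z^\nu w'|,\qquad f_i=\sum_{|\nu|\leq i}\ell^{|\nu|}|Z^\nu F'|,\\
n_i=\sum_{|\nu|\leq i}\sum_j\ell^{|\nu|+1}(|a_j|+|\varpi|)\,|\p_\xi Z^\nu w'_j| .
\end{gather*}
Let $H_\nu$ be the commutator of $Z^\nu$ with the operator in \eqref{diag}, applied to $w'$. The Leibniz rule and (L3) give $\ell^{|\nu|}|H_\nu|\leq C(m_{|\nu|}+n_{|\nu|-1})$. The commuted equation gives $n_i\leq C(m_{i+1}+f_i+n_{i-1})$. By induction,
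\[
\ell^{|\nu|}|H_\nu|\leq C(m_{|\nu|}+f_{|\nu|}).
\]
So $RZ^\nu w'$ solves the interior equation of \eqref{lin} with a source bounded by $C\ell^{-|\nu|}t^{-1}(m_{k_1}+f_{k_1})$.

If $Z^\nu$ contains $\varpi\p_\xi$, its trace vanishes, and we take zero for the front and the boundary source. Otherwise we take the front $Z^\nu\varphi$. After multiplication by $\ell^{|\nu|}$, the boundary commutators are bounded by $C\ell^{1/2}$ times a sum of terms $\ell^{|\nu'|}|Z^{\nu'}w'|$, $\ell^{|\nu'|}|\nabla Z^{\nu'}\varphi|$ and $\ell^{|\nu'|}|Z^{\nu'}\varphi|$, with $|\nu'|<|\nu|$.

Apply \eqref{base} and sum over $\nu$. The interior commutators are absorbed if $N$ is large in terms of $C_0$ and $k_1$. The boundary commutators are absorbed because $\ell^{1/2}t^{-3/4}\leq T^{1/4}$. Removing the weights costs a power of $t_*$.
\end{proof}

\section{Shock development}\label{newton}
We now prove Theorem \ref{main}. Set
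\[
\delta_{n+1}=\delta_n^{1.01},\qquad\ell_n=\delta_n^\epsilon,\qquad t_n=\delta_n^\theta .
\]
The parameters are chosen in this order. First $\epsilon=10^{-4}/(d+k+10)$. Next $K=20k_1$, with $k_1\geq2000/\epsilon$. Then $\theta$ is small in terms of $K$, and finally $\delta_0$ is small.

In step $n$ we write $\delta=\delta_n$, $\delta'=\delta_{n+1}$ and $\ell=\ell_n$. The notation $P\lesssim Q$ now means $P\leq Ct_{n+1}^{-C}Q$, with $C$ independent of $n$ and $\theta$. By the choice of $\theta$ and $\delta_0$, each such factor is at most $\ell^{-1/4}$. Also, a quantity that is $O(t^\infty)$ is at most $\delta_n^2$ for $t\leq5t_n$, for every $n$.

We work on boxes $Q_n=\{0<t<T_n,\ |t\xi|<r_n,\ |y|<r_n\}$. Here $T_0=2t_0$ and $r_0$ is small and fixed. Both $T_n$ and $r_n$ decrease by $10t_{n+1}$ in step $n$, so they have positive limits. Put
\[
|f|_{i,\delta}=\sum_{l+|\nu|=i}\rho_\delta^l\,|\p_\xi^l\p_{t,y}^\nu f| .
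\]
We construct $(u_n,h_n)$ on $Q_n$, smooth on each side of $\xi=0$, with three properties. Here $h_n$ denotes the $n$th iterate of the whole vector $h$.
\begin{itemize}
\item[(I)] $u_n=u^{\delta_n}$ and $h_n=h^a$ for $t\leq t_n$.
\item[(II)] Let $W=u_n-u^{\delta_n}$ and $M_n=\sum_{j<n}\delta_j^{1/20}\leq1$. For $0\leq i\leq K$,
\[
|W|_{i,\delta_n}+|\p_\xi W|_{i,\delta_n}+|h_n-h^a|_{i,\delta_n}\leq M_n\,t^{10}\,\ell_n^{-(i-3)_+}.
\]
\item[(III)] On $Q_n\cap\{t\geq t_n\}$ we have $\|\cR\|_{L^2}+\|\cG\|_{L^2}\leq\delta_n^{1.7}$ and $|\cE_j|\leq\delta_n^{1.15}$.
\end{itemize}
For $n=0$ we take $(u^{\delta_0},h^a)$ and use Lemma \ref{moll}.

Call a function $f$ a \emph{small increment at scale} $\ell_*\in[\ell_{n+1},\ell_n]$ if it vanishes for $t\leq t_{n+1}$ and
\[
|f|_{i,\delta'}+|\p_\xi f|_{i,\delta'}\lesssim\delta^{1/10}\ell_*^{-i}\qquad(i\leq K).
\]
Adding a small increment preserves (II), with $(\delta',\ell_*)$ in place of $(\delta,\ell)$. It raises $M_n$ by at most $\delta^{0.09}$.

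\subsection{Refinement near the crease}
Let $\chi(\tau)$ equal $1$ for $\tau\leq\frac12$ and $0$ for $\tau\geq1$. Put
\[
u=u_n+\chi(t/t_n)(u^{\delta'}-u^\delta),\qquad h=h_n .
\]
Then $u=u^{\delta'}$ for $t\leq t_n/2$. By Lemma \ref{moll}, $u-u^{\delta'}$ differs from $u_n-u^\delta$ by a small increment at scale $\ell$.

For $t\leq t_n$, the function $u$ is a convex combination of $u^\delta$ and $u^{\delta'}$. Their difference is $O(\delta^{7/4})$ in $L^2$ and $O(\delta^{5/4})$ in $L^\infty$, and its gradient is $\lesssim\delta^{1/4}$. So on $t\geq t_{n+1}$,
\begin{equation}\label{res}
\|\cR\|_{L^2}+\|\cG\|_{L^2}\lesssim\delta^{1.7},\qquad|\cE_j|\lesssim\delta^{1.15}.
\end{equation}
By (II), the derivatives of order $i\leq K-1$ of these residuals are $\lesssim\ell^{-i}$. For $\cR$ the derivatives are weighted with $\rho_{\delta'}$. Interpolating with \eqref{res}, we obtain
\begin{equation}\label{interp}
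|Z^\nu\cE_j|\leq\delta'\ell^{1-|\nu|}\quad(|\nu|\leq k_1),\qquad|\cR|+|\p_\xi\cR|\lesssim\delta\quad\text{on }\operatorname{supp}\chi_0 .
\end{equation}

\subsection{The linearized problem}
Put $\mathsf M^0=Df^0S^{-1}$, and define $\mathsf M^1$ and $\mathsf M^y$ likewise. These matrices are symmetric by (H1). Let
\begin{gather*}
\cA^t=\frac{\Xi_\xi}t\mathsf M^0,\qquad\cA^y=\frac{\Xi_\xi}t\mathsf M^y,\qquad\cA^x=\mathsf M^1-\Big(\Xi_t-\frac{\xi\Xi_\xi}t\Big)\mathsf M^0-\Xi_y\cdot\mathsf M^y,\\
b^t=t^{-1/2}[f^0],\qquad b^y=t^{-1/2}[f^y].
\end{gather*}
We vary $h_0$ by $\psi=t^{-1/2}\varphi$, and we vary $u$ by
\[
Y=S^{-1}w+\chi_0\psi\,\p_\xi u/\Xi_\xi .
\]
Thus $S^{-1}w$ is the variation at a fixed physical point, which is the good unknown of \cite{Al89}. The chain rule gives
\begin{equation}\label{var}
\begin{aligned}
d\cR(Y,\psi)&=\frac t{\Xi_\xi}\p_\alpha(\cA^\alpha w)+\chi_0\psi\,\p_\xi\cR/\Xi_\xi,\\
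d\cG(Y,\psi)&=[\cA^xw]-\p_t(b^t\varphi)-\p_y\cdot(b^y\varphi)+\psi[\cR].
\end{aligned}
\end{equation}

We check (L1)--(L3) with $t_*=4t_{n+1}$ and a constant $C_0$ independent of $n$ and $\theta$.

{\it First-order bounds.} By Proposition \ref{app}, Lemma \ref{moll} and (II) with $i\leq3$, the quantities $Du$, $\p_yu$ and $(1+|\xi|)\p_\xi u$ are bounded. Near the lines so are $D\p_\xi u$ and $\p_y\p_\xi u$. This gives (L1), and $R$ exists by (H2).

Condition (L2) follows from \eqref{nearshock}, with $e$ the eigenvector that equals $t^{-1/2}S[u]+O(\sqrt t)$. For its last inequality, let $r_0$ be the right eigenvector for $\lambda_0$. Second-order perturbation theory gives, at $u_*$,
\[
\p_\eta^2\lambda_0(\eta,\eta)=-2\sum_{j\geq1}\frac{|\Pi_j(\eta\cdot B)r_0|_S^2}{(\lambda_j-\lambda_0)|r_0|_S^2}.
\]
By (H3), therefore, $(\eta\cdot B)r_0$ is not parallel to $r_0$ for any $\eta\neq0$.

It remains to bound $Za_j$. Near the $j$th line, $Da_j$ and $\p_ya_j$ are uniformly Lipschitz in $\xi$. On the line they equal $-D\cE_j$ and $-\p_y\cE_j$, which are at most $\delta'$ by \eqref{interp}. So $|Za_j|\leq C|\varpi|$ there. Near $\xi=0$, \eqref{nearshock} gives $|Za_0|\leq C\omega\leq C|a_0|$. In all other cases $|Za_j|\leq C(1+|\xi|)\leq C(|a_j|+|\varpi|)$.

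{\it Higher-order bounds.} By (II), the $Z^\nu$-derivatives of $u$, $\p_\xi u$ and $\nabla h$ are $\lesssim\ell^{-(|\nu|-2)_+}$. The same holds for smooth functions of these quantities. For $|\nu|\geq2$ this is better than (L3) requires by a factor $\ell$, which absorbs the powers of $t_{n+1}$. The same reasoning applies to $C'$ and to the boundary coefficients for $|\nu|\geq1$. Near the $j$th line, the factor $|\varpi|$ in the bound for $Z^\nu a_j$ comes again from \eqref{interp} and the bound on $\p_\xi u$.

{\it Localization.} We compose all coefficients with a smooth map of $\mathbb R\times\mathbb T^{d-1}$ into the spatial section of $Q_n$. The map acts separately on $t\xi$ and on $y$, has bounded differential, and is constant in $t\xi$ for $|t\xi|\geq r_0$. It is the identity on the section shrunk by $t_{n+1}$. This preserves (L1)--(L3).

Let $\tilde\chi$ be a cutoff supported in that smaller box and in $t>4t_{n+1}$. We take $\tilde\chi=1$ where $t\geq5t_{n+1}$, on the box shrunk by $2t_{n+1}$. Solve \eqref{lin} with
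\[
F=-\tilde\chi\,\Xi_\xi\cR/t,\qquad G=-\tilde\chi\,\cG .
\]
Proposition \ref{L2} and \eqref{res} give
\begin{equation}\label{Ylow}
\|Y\|_{L^2}+\|\psi\|_{L^2}\lesssim\delta^{1.7}.
\end{equation}
Proposition \ref{high} bounds the conormal derivatives. Near $\xi=0$ we have $|a_j|\geq c\sqrt t$ for all $j$, so \eqref{diag} supplies the normal derivatives there. Hence
\begin{equation}\label{Yhigh}
\big\||Y|_{i,\delta'}\big\|_{L^2}+\|\nabla^i\psi\|_{L^2}\lesssim\ell^{-i}\qquad(i\leq k_1).
\end{equation}

\subsection{Smoothing and the new residual}
Let $\ell'=\ell^{1.005}$. Introduce the variable $\varsigma=\int_0^\xi d\xi/\rho$, where $\rho\approx\rho_{\delta'}$ is smooth and $|\rho^{(i)}|\leq C_i\rho^{1-i}$. Let $J$ be convolution in $(t,\varsigma,y)$ at scale $\ell'$, with a compactly supported kernel whose moments of orders $1,\dots,K$ vanish. We take the kernel one-sided in $\varsigma$, so that the two sides of the shock are smoothed separately. On functions of $(t,y)$ we use the corresponding convolution in $(t,y)$.

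We have $d\xi=\rho\,d\varsigma$, and $\rho\gtrsim\delta'$ varies slowly in $\varsigma$. So \eqref{Ylow} gives
\begin{equation}\label{JY}
|JY|_{i,\delta'}+|\nabla^iJ\psi|\lesssim\delta^{1.7}\,\delta'^{-1/2}\,\ell'^{-i-(d+1)/2}\lesssim\delta^{1.19}\ell'^{-i}\qquad(i\leq K+1).
\end{equation}
In particular $|\p_\xi JY|_{i,\delta'}\lesssim\delta^{0.17}\ell'^{-i}$, and $JY$, $J\psi$ are small increments at scale $\ell'$. They vanish for $t\leq3t_{n+1}$. Since $(\ell'/\ell)^{k_1}\leq\delta^{10}$, \eqref{Yhigh} gives
\[
\|Y-JY\|_{H^1}+\|\psi-J\psi\|_{H^1}\lesssim\delta^5 .
\]

Replace $u$ by $u+JY$ and the front $h_0$ by $h_0+J\psi$. By \eqref{var}, the new interior residual is the sum of four terms.
\begin{itemize}
\item The term $(1-\tilde\chi)\cR$. On the smaller box it is supported in $t\leq5t_{n+1}$, where the old function was $u^{\delta'}$. By Lemma \ref{moll} its norm is $\lesssim\delta'^{1.75}$.
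\item The term $\chi_0\psi\,\p_\xi\cR/\Xi_\xi$. Its norm is $\lesssim\delta^{2.7}$ by \eqref{interp} and \eqref{Ylow}.
\item The smoothing error, whose norm is $\lesssim\delta^5$.
\item The quadratic remainder. The residual is linear in $\nabla u$, so each term of this remainder contains a factor $JY$, $J\psi$ or $\nabla J\psi$. We put that factor in $L^2$ and the other in $L^\infty$. The norm is $\lesssim\delta^{1.7}\ell'^{-1}\delta^{0.17}\lesssim\delta^{1.86}$.
\end{itemize}
The same decomposition applies to $\cG$, whose quadratic remainder is $\lesssim\delta^{2.3}$ by \eqref{JY}. Since $\delta'^{1.7}=\delta^{1.717}$, on $t\geq t_{n+1}$ we get
\begin{equation}\label{newres}
\|\cR\|_{L^2}+\|\cG\|_{L^2}\lesssim\delta'^{1.75}.
\end{equation}
By \eqref{JY}, we still have $|\cE_j|\lesssim\delta^{1.15}$.

\subsection{Moving the weak surfaces}
We keep $u$ fixed as a function of the physical variables, and we correct $\sigma_j$ for $j\geq1$. Solve the linearized eikonal equation
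\[
\p_tg_j-\p_\eta\lambda_j\cdot\p_yg_j-(\nabla_u\lambda_j\cdot\p_xu)\,g_j=-\hat\chi\,\cE_j
\]
with zero past data, localized in $y$ as before. Here $\p_x$ is the physical derivative. The cutoff $\hat\chi$ is supported in $t\geq2t_{n+1}$ and equals $1$ for $t\geq3t_{n+1}$.

The zero-order coefficient and the gradient of $\p_\eta\lambda_j$ are $O(1/t)$, with a constant independent of $n$ and $\theta$. So integration along characteristics loses only a power of $t_{n+1}$, and $|g_j|\lesssim\delta^{1.15}$. Differentiating the equation and using (II) at scale $\ell'$, we also get $|\nabla^ig_j|\lesssim\ell'^{-i}$ for $i\leq K-1$.

Let $\tilde g_j$ be the smoothing of $g_j$ at scale $\ell_{n+1}=\ell^{1.01}$. Then
\[
|\nabla^i\tilde g_j|\lesssim\delta^{1.15}\ell_{n+1}^{-i},\qquad\|g_j-\tilde g_j\|_{C^1}\lesssim\delta^5 .
\]
Replace $\sigma_j$ by $\sigma_j+\tilde g_j$. Since $|\p_x^2u|\lesssim1/\delta'$, the quadratic error in $\cE_j$ is $\lesssim\delta^{2.3}\ell_{n+1}^{-2}/\delta'\lesssim\delta^{1.28}$. For $t\leq3t_{n+1}$ the uncorrected part is the defect of $u^{\delta'}$, which is $\lesssim\delta'^{1.25}$. Hence the new defect is at most $\delta'^{1.15}$ on $t\geq t_{n+1}$. This change of coordinates does not affect \eqref{newres}. So (III) holds at level $n+1$, and (I) holds by the choice of the cutoffs.

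It remains to check (II). In the new coordinates the solution is
\[
u_{n+1}(t,\xi,y)=u(t,\xi+H,y),\qquad\text{where }\ \Xi^{\rm old}(t,\xi+H,y)=\Xi^{\rm new}(t,\xi,y).
\]
The function $H$ vanishes for $t\leq t_{n+1}$ and near $\xi=0$. Its derivatives of order $i\leq K$, and those of $\p_\xi H$, are $\lesssim\delta^{1.15}\ell_{n+1}^{-i}$. In particular $|H|/\rho_{\delta'}\lesssim\delta^{0.14}$.

Write $u=u^{\delta'}+W$. By the mean value theorem, $u^{\delta'}(\xi+H)-u^{\delta'}(\xi)$ is a small increment at scale $\ell_{n+1}$. By the chain rule, a derivative of $W(\xi+H)$ is the same derivative of $W$ evaluated at $\xi+H$, plus terms that contain a derivative of $H$. These terms obey the bounds of a small increment. The weight $\rho_{\delta'}$ changes by a factor $1+O(\delta^{0.13})$. No derivative is lost. Altogether, $M_n$ grows by at most $C\delta^{0.09}\leq\delta^{1/20}$ in step $n$. This closes the induction.

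\subsection{Passage to the limit}
The estimates above, with the mean value theorem for the last change of coordinates, show that for $i\leq k$
\[
|u_{n+1}-u_n|_{i,\delta'}+|\p_\xi(u_{n+1}-u_n)|_{i,\delta'}+|h_{n+1}-h_n|_{i,\delta'}\lesssim\delta^{1/10}\ell_{n+1}^{-k-1}
\]
on $t\geq t_{n+1}$. The right side is summable by the choice of $\epsilon$. So, locally in $t>0$, the sequence $u_n$ converges in $C^1$ up to the boundary on each side of $\xi=0$. It converges in $C^k$ off the lines, and $h_n$ converges in $C^k$. By (III), the limit satisfies $\cR=0$, $\cG=0$ and $\cE_j=0$. It is therefore a weak solution for $t>0$, and the lines are characteristic.

By (II), $|u-u^a|\leq t^{10}$ and $|h-h^a|+|\nabla(h-h^a)|\leq Ct^{10}$. Hence $u$ tends uniformly to the trace of the given solution as $t\to0$. The two together form a weak solution near the origin. By \eqref{nearshock}, the jump is comparable to $\sqrt t$, and
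\[
\lambda_0(u^\pm,\p_y\sigma_0)-\p_t\sigma_0=\mp\beta\sqrt{\beta t}+O(t^{3/4}),\qquad\lambda_1(u^\pm,\p_y\sigma_0)>\p_t\sigma_0 .
\]
These are the Lax inequalities. Returning to the original time variable, we obtain Theorem \ref{main}.\hfill$\Box$

\section{Pre-shocks without symmetry}\label{examples}
We finally show that smooth pre-shocks exist with arbitrary dependence on $y$. The formal part of the construction is that of Alinhac \cite{Al95}.

\begin{prop}
Assume {\rm(H1)} and {\rm(H2)}. Let $u_c(y)$ be smooth with $u_c(0)=u_*$, and put $\Pi(y)=\Pi_0(u_c(y),0)$. Prescribe the Taylor series of $\Pi\su(z,0,y)$ in $z$ and of $(I-\Pi)\su(0,t,y)$ in $t$, with smooth coefficients in $y$. We require only that $\su(0,0,y)=u_c(y)$ and $\nabla_u\lambda_0\cdot\Pi\su_z(0)<0$. Then there is a pre-shock with these series and with $t_c=0$.

For 2D elastic waves one can achieve in addition $\operatorname{curl}F=0$, provided that the series of $F_y(0,t,y)$ is left unprescribed. Here $F_x$ and $F_y$ are the columns of $F$.
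\end{prop}

\begin{proof}
Take $X(z,0,y)=z^3$. We solve $X_t=\lambda_0(\su,X_y)$, and the equation obtained by setting \eqref{blow} equal to zero, as formal series in $(z,t)$. The $\Pi_0$-component of the latter is implied by $\Pi_0(\su_t+B\cdot\su_y)=0$. At each degree this determines $\Pi\p_t\su$ from terms of lower degree. The other components determine $(I-\Pi)\p_z\su$, because $\mu$ vanishes at $z=t=0$. The prescribed series supply the remaining coefficients. Conditions \eqref{cusp} hold, since $X_{zt}(0)=\nabla_u\lambda_0\cdot\su_z(0)$.

Realize the series by Borel's lemma. Then \eqref{blow} is flat at $z=t=0$. We correct the Taylor coefficients of $\su$ in $t$ one after another, each time dividing a flat function by $\mu(z,0,y)=3z^2$. This makes \eqref{blow} of size $O(t^\infty)$.

The resulting function $\bar u$ on $t<0$ has residual $O(|t|^\infty)$, with all derivatives. It satisfies $|\nabla^i\bar u|\leq C_i|t|^{1/2-3i/2}$ for $i\geq1$. Cut off $\bar u-u_*$ and the residual outside a neighborhood of the origin. Solve for a correction $w$ backward from $t=-1/n$, with zero data. By (H1), for $s>d/2+1$ the quantity $E=\sum_{i\leq s}|t|^{3i/2}\|\nabla^iw\|_{L^2}$ satisfies
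\[
dE/d|t|\leq C_sE/|t|+O(|t|^\infty)
\]
as long as $|w|\leq|t|^{1/2}$ and $|\nabla w|\leq1/|t|$. So $E=O(|t|^\infty)$ on a fixed interval, uniformly in $n$. Letting $n\to\infty$ gives an exact solution $\bar u+w$ near the origin. Since $w$ is flat at $t=0$, it is smooth in $(z,t,y)$.

For elastic waves, let $v=\p_tU$ and let $\Omega=\operatorname{curl}F$, computed in the physical variables. In the variables $(z,t,y)$, the equation $\p_tF=\nabla v$ gives
\[
X_t\Omega=\p_tF_y+X_y\p_tF_x-\p_yv-X_t\p_yF_x,\qquad\mu\,\p_t\Omega=X_t\p_z\Omega .
\]
The components $F_y$ belong to the zero speed, so they are among the data on $z=0$. By the first identity we can choose them recursively so that $\Omega=0$ on $z=0$. By the second, $\Omega$ then vanishes as a formal series. After Borel's lemma, $\Omega|_{t=0}$ is flat at $z=0$, and we remove it by subtracting its primitive in $x$ from $F_y$. For the exact solution $\Omega$ is independent of time, so it vanishes.
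\end{proof}

\end{document}
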